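\documentclass{article}
\usepackage[english]{babel}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\usepackage{enumerate}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\newcommand{\norm}[1]{\left\Vert #1\right\Vert}
\newcommand{\Real}{\mathbb R}
\newcommand{\Integer}{\mathbb Z}
\newcommand{\Half}{\mathbb H}
\newcommand{\eps}{\varepsilon}
\newcommand{\K}{\mathcal K}
\newcommand{\U}{\mathcal U}
\newcommand{\Q}{\mathcal Q}
\newcommand{\LP}{\mathrm{LP}}
\newcommand{\la}{\mathsf a}
\newcommand{\lb}{\mathsf b}
\newcommand{\lc}{\mathsf c}
\newcommand{\lf}{\mathsf f}
\newcommand{\lw}{\mathsf w}

\title{A Linear Programming Principle for Plateau's Problem\\ and the Complexity of Least-Area Surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the computation of a least-area surface of prescribed topological type spanning given curves in $\Real^d$, $d\ge3$. For disks we approximate this non-convex problem by a linear program that has a polyhedral disk among its optimal solutions. We deduce that, for every fixed genus and number of boundary curves, a surface whose area is within $\eps$ of the global minimum can be computed in time $\exp(O(\log^3(1/\eps)))$ times a polynomial in the input length. We then prove that the exponent $3$ is optimal under the Exponential Time Hypothesis, for every such topological type and already for simple polygons in $\Real^3$. Under this hypothesis, solving Plateau's problem to inverse polynomial accuracy is therefore neither possible in polynomial time nor NP-hard.
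\end{abstract}

\section{Introduction}

The theorem of Douglas and Rad\'o \cite{douglas,rado} states that every rectifiable Jordan curve in Euclidean space bounds a disk of least area. The disk is obtained by minimizing the Dirichlet energy over maps whose boundary values trace the curve. The energy is convex but the constraint is not, and descent methods in general find only a local minimum. Dym, Lipman and Slutsky \cite{dls} discovered a case in which this difficulty disappears. When the curve is a planar triangle, the constraint can be relaxed to a linear one without changing the minimizer, and the solution, which is a Riemann mapping, is approximated by solving one linear system. This raises a question about curves in space: can the global minimum of Plateau's problem be found by a linear method, and what does it cost to find it by any method?

In this paper we answer both parts of the question. We construct a \emph{linear program} whose value is within $\eps$ of the least area, for an arbitrary closed polygon of length at most one. It is a relaxation of the problem of assembling a disk from a finite list of patches, and the relaxation is \emph{tight}. Its size is $\exp(O(\log^3(1/\eps)))$. This gives an algorithm with the same dependence on $\eps$, which we extend to the Plateau--Douglas problem with any fixed genus and number of boundary curves. We also prove a matching lower bound. Under the Exponential Time Hypothesis, no algorithm achieves an exponent smaller than $3$. The cost of accuracy $\eps$ in Plateau's problem is thus
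$$\exp\left(\log^{3+o(1)}(1/\eps)\right).$$
In particular, under this hypothesis, no relaxation that can be written down and solved in time polynomial in $1/\eps$ and the input length is accurate for all space curves.

The exponent has a geometric meaning. A minimal disk can be cut recursively along arcs that have hyperbolic length $O(\log(1/\eps))$, apart from negligible ends. On each unit of hyperbolic length the surface is described by $O(\log(1/\eps))$ Taylor coefficients, each with $O(\log(1/\eps))$ bits. The two sides of a cut therefore share only $O(\log^3(1/\eps))$ bits. For the lower bound we build curves whose minimal surface uses all three factors. It carries $k$ numbers of $k$ bits at each of $k$ length scales, where $k=\log^{1-o(1)}(1/\eps)$.

Throughout, surfaces are maps, as in the classical theory, and may intersect themselves. Accuracy is measured by area. Our constants are large, and we do not propose the algorithm for practical use.

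\section{Related work}

Numerical work on Plateau's problem goes back to Douglas \cite{douglasnum}. Finite element methods were developed in \cite{tsuchiya,pp,dh}, and convergence of discrete minimizers or almost minimizers is proved in \cite{tsuchiya,sw}. These results leave a non-convex discrete problem to be solved. Exhaustive search over meshes takes time exponential in a power of $1/\eps$, and we know of no better bound in the literature for space curves.

If the genus is left free, the oriented problem in $\Real^3$ is convex. It can be solved by network flows or linear programming \cite{sullivan,dunfield}; see also \cite{parks,wang}. These methods do not control the topology of the solution. For plane curves, the least area of a disk is computed in polynomial time by dynamic programming over cancellations in a free group \cite{nie,chang}; see also \cite{ivanov}. Dynamic programming also finds the least-area triangulation of a space polygon without additional vertices \cite{barequet}, whose area need not be close to the infimum. Agol, Hass and Thurston \cite{aht} proved NP-hardness of a least spanning area problem in which a $3$-manifold is part of the input. Their reduction uses the topology of that manifold.

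We borrow several ideas. Tight linear relaxation of Plateau's problem comes from \cite{dls}, although our relaxation is a different one. The passage from dynamic programs to integral linear programs is due to Martin, Rardin and Campbell \cite{mrc}. Randomly shifted dyadic grids are standard in approximation algorithms \cite{arora} and in harmonic analysis \cite{ntv}. Short power series on a hierarchy of boxes underlie the fast multipole method \cite{gr} and Bishop's conformal mapping algorithm \cite{bishop}. Small separators in the hyperbolic plane lead to quasi-polynomial algorithms in \cite{kb}. The device with which we force a surface to make choices is a spatial version of the cancellation argument of \cite{nie}.

\section{A linear programming principle for Plateau's problem}

Fix $d\ge3$ and a compact connected oriented surface $\Sigma$ with non-empty boundary. Constants denoted by $C$ or implied by $O(\cdot)$ depend only on $d$ and $\Sigma$. A \emph{contour} $\Gamma$ assigns a closed Lipschitz curve in $\Real^d$, not necessarily simple, to each boundary circle of $\Sigma$. It is \emph{normalized} if it lies in the unit ball and has total length at most $1$. The least area is
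$$A_\Sigma(\Gamma)=\inf_X E_A(X),\qquad E_A(X)=\int_\Sigma|X_u\wedge X_v|,$$
where $X:\Sigma\to\Real^d$ ranges over Lipschitz maps whose boundary values trace $\Gamma$ monotonically. For the disk we write $A(\Gamma)$. The Dirichlet energy $E_D(X)=\frac12\int|\nabla X|^2$ satisfies $E_D\ge E_A$. We write $|\alpha|$ for the length of a path, and use three standard facts.

\begin{enumerate}[(F1)]
\item For polygonal contours, the infimum may be taken over piecewise linear (PL) maps, or over smooth maps.
\item Two paths $\alpha,\beta$ with the same parameter interval are joined by a strip of area at most $\frac12\norm{\alpha-\beta}_\infty(|\alpha|+|\beta|)$. One takes the linear homotopy or, for PL paths, a zigzag of triangles. This bounds the change in $A_\Sigma$ when a contour is moved.
\item Deleting a closed subpath $v$ from a closed curve changes $A$ by at most $A(v)$. Also $A(uvu^{-1})=A(v)$, and a loop contained in a polygonal tree has $A=0$.
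\end{enumerate}

We now define the linear program for disks. Let $N$ be a sufficiently large power of two. Let $P=p_0p_1\dots p_N$, $p_N=p_0$, be a closed polygon with edges of length at most $1/N$, and put $h=N^{-4}$.

The \emph{model} $\K\subset\mathbb C$ is the union of the box $Q=[0,1]\times[\frac12,1]$ and the three legs $\{0,\frac12,1\}\times[0,\frac12]$. Its \emph{feet} are $0,\frac12,1$. Its vertices are its points in $h\Integer^2$; they divide the legs into segments and $Q$ into squares, which we split into triangles. Let $\tau_0:[0,3]\to\K$ be the unit speed path through $0,\mathrm i,1+\mathrm i,1$, and let $\tau_1=\tau_0/2$ and $\tau_2=(1+\tau_0)/2$. Choose $O(\log N)$ vertices $z_j$, of heights $y_j>0$, and for each vertex $v$ other than the feet an index $j(v)$ with $|v-z_{j(v)}|\le y_{j(v)}/4$. A bounded number of $z_j$ at each dyadic height suffices.

\begin{definition}\label{def:patch}
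A \emph{patch} with labels $0\le a\le b\le c\le N$ is a PL map $\Psi:\K\to\Real^d$ that takes the feet to $p_a,p_b,p_c$ and every other vertex $v$ to
$$\Psi(v)=p_a+\operatorname{Re}\sum_{\nu=0}^{8\log_2N}e_{j\nu}\left(\frac{2(v-z_j)}{y_j}\right)^{\nu},\qquad j=j(v),$$
where $e_{j\nu}\in h^2(\Integer+\mathrm i\Integer)^d$ and $|e_{j\nu}|\le N$. Its \emph{upper cut} is the path $\Psi\circ\tau_0$, with labels $(a,c)$. Its \emph{lower cuts} are $\Psi\circ\tau_1$ and $\Psi\circ\tau_2$, with labels $(a,b)$ and $(b,c)$.
\end{definition}

A \emph{cut} is one of these labeled paths, or a straight segment from $p_a$ to $p_c$, parameterized on $[0,3]$, with labels $(a,c)$, $a\le c$. Let $\alpha_*$ be the constant segment with labels $(0,N)$.

\begin{definition}
A \emph{move} has one cut as its head, up to two cuts as its tails, and a cost. There are three kinds.
\begin{enumerate}[(i)]
\item An \emph{end} has as head a segment with $c-a\le1$, and no tail. It costs $N^{-2}$.
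\item A \emph{seam} has head $\alpha$ and tail $\beta$, any two cuts with the same labels. It costs $N^{-2}+\frac12\norm{\alpha-\beta}_\infty(|\alpha|+|\beta|)$. Here distances are measured in the $\ell^1$ norm, to keep the cost rational.
\item A \emph{patch move} has as head the upper cut of a patch $\Psi$, and as tails its lower cuts. It costs $N^{-2}+E_D(\Psi|_Q)$.
\end{enumerate}
\end{definition}

For a move $m$, let $\partial m$ be its head minus the sum of its tails, in the real vector space with the cuts as basis. The linear program is
\begin{subequations}\label{e:lp}
\begin{align}
\min_{x}&\quad\sum_m\mathrm{cost}(m)\,x_m\\
\mathrm{s.t.}&\quad\sum_m x_m\,\partial m=\alpha_*,\qquad x_m\ge0 .
\end{align}
\end{subequations}
The variables are real, so a feasible point need not describe a surface. Our first result says that nothing is lost by this.

\begin{theorem}\label{thm:lp}
Problem \eqref{e:lp} has $\exp(O(\log^3N))$ variables and constraints, and its value satisfies
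$$A(P)\le\LP(P)\le A(P)+CN^{-1/2}.$$
It has an integer optimal solution whose moves fit together into a PL disk spanning $P$, with $N^{O(1)}$ triangles and area at most $\LP(P)$.
\end{theorem}

The next two theorems determine the complexity of the problem. In both, the input is a normalized polygonal contour $\Gamma$ with rational vertices, written with $n$ bits, and a small $\eps>0$.

\begin{theorem}\label{thm:upper}
A deterministic algorithm computes a PL map $X:\Sigma\to\Real^d$ spanning $\Gamma$, with $E_A(X)\le A_\Sigma(\Gamma)+\eps$, in time
$$n^{O(1)}\exp\left(O(\log^3(1/\eps))\right).$$
\end{theorem}

The Exponential Time Hypothesis (ETH) asserts that, for some $c>0$, 3-SAT with $v$ variables cannot be decided in time $O(2^{cv})$. By the sparsification lemma \cite{ipz}, it implies that formulas with at most $v$ variables and at most $v$ clauses cannot be decided in time $2^{o(v)}$.

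\begin{theorem}\label{thm:lower}
Assume ETH. For each $\Sigma$ and $d\ge3$, no algorithm computes $A_\Sigma(\Gamma)$ to within $\eps$ in time
$$n^{O(1)}\exp\left(O\left(\frac{\log^3(1/\eps)}{(\log\log(1/\eps))^{16}}\right)\right),$$
even if $\Gamma$ consists of disjoint simple polygons in $\Real^3$.
\end{theorem}

Since ETH also excludes a quasi-polynomial algorithm for 3-SAT, the two theorems give:

\begin{corollary}
Assume ETH. Computing $A_\Sigma(\Gamma)$ to within $\eps$, with $1/\eps$ given in unary, is neither solvable in polynomial time nor NP-hard.
\end{corollary}

\section{Proof of tightness and convergence (Theorem \ref{thm:lp})}

A patch is given by three labels and $O(\log^2N)$ coefficients, each with $N^{O(1)}$ possible values. This gives the size of \eqref{e:lp}.

An \emph{assembly} for a cut $\alpha$ is a finite tree of moves, defined recursively as a move with head $\alpha$ together with an assembly for each of its tails. Every cut has one, by induction on $c-a$. If $c-a\le1$, use a seam and an end. Otherwise use a seam and a patch with $a<b<c$. Let $V(\alpha)$ be the least total cost of an assembly for $\alpha$. It is attained because each move costs at least $N^{-2}$.

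\begin{lemma}\label{lem:tight}
$\LP(P)=V(\alpha_*)$. Every assembly for $\alpha_*$ gives a PL disk spanning $P$, with $N^{O(1)}$ triangles per move, whose area is at most the cost of the assembly.
\end{lemma}
\begin{proof}
Counting the moves of an assembly for $\alpha_*$ gives an integer feasible point of the same cost. Conversely, extend $V$ linearly. By its definition $V(\partial m)\le\mathrm{cost}(m)$, so every feasible $x$ has cost at least $\sum x_mV(\partial m)=V(\alpha_*)$.

For an assembly for a cut $\alpha$ with labels $(a,c)$, we build inductively a disk bounded by $\alpha$ and $p_ap_{a+1}\dots p_c$. An end gives a disk of area zero. For a seam, attach the strip of (F2) to the disk of the tail. For a patch move, widen each leg of $\K$ to a spike with its tip at the foot, and map the spike through the leg. This turns $\Psi$ into a PL disk bounded by its three cuts, of area at most $E_D(\Psi|_Q)$. Attach the disks of the two tails to it.
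\end{proof}

It remains to find an assembly for $\alpha_*$ of cost at most $A(P)+CN^{-1/2}$. An optimal assembly then has cost $O(1)$, hence $O(N^2)$ moves, and the theorem follows.

By general position and (F2), there is a simple closed polygon $\gamma:[0,1]\to\Real^d$ that is $1$-Lipschitz, with $|\gamma(a/N)-p_a|\le1/N$ and $A(\gamma)\le A(P)+1/N$. The Douglas--Rad\'o theorem \cite{douglas,rado} (see also \cite[Ch.~4]{dhs}) gives a harmonic, weakly conformal map of the disk, which extends continuously to a homeomorphism of the circle onto $\gamma$ and has energy at most $A(\gamma)$. Transfer it to a map $X$ of the upper half-plane $\Half$, so that $X(x)=\gamma(s(x))$ for an increasing homeomorphism $s:\Real\to(0,1)$. Write $X=\operatorname{Re}F$ with $F:\Half\to\mathbb C^d$ holomorphic.

For an interval $I=[x_I,x_I+t]$ put $X_I(z)=X(x_I+tz)$ and $F_I(z)=F(x_I+tz)$. Let $\U_\vartheta$ be the union of the closed disks of radius $\vartheta\operatorname{Im}z$ around the points $z\in\K\cap\Half$, and define
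$$w_I=\sup_{z\in\U_{1/2}}(\operatorname{Im}z)^{3/4}\,|F_I'(z)|.$$
A \emph{dyadic grid} is a nested family of partitions of $\Real$ into intervals of length $2^j$, one for each $j\in\Integer$.

\begin{lemma}\label{lem:grid}
There is a dyadic grid, with every bounded set contained in one of its intervals, for which $\sum_Iw_I^{3/2}\le C$.
\end{lemma}
\begin{proof}
The derivative $X_x$ is the Poisson integral of a measure of total variation $|\gamma|\le1$. Conformality gives $|F'|=\sqrt2\,|X_x|$, so $F'$ has norm at most $\sqrt2$ in the Hardy space $H^1(\Half)$. By the Hardy--Littlewood maximal theorem for this space \cite[Ch.~II, Thm.~3.1]{garnett}, the function $f(x)=\sup_y|F'(x+\mathrm iy)|$ has integral at most $C$. Also $|F'|\le C/y$, since the image of $X$ has diameter at most $1$. Hence
\begin{equation}\label{e:hl}
\int_\Half|F'|^{3/2}y^{-1/2}\le\int_\Real\int_0^\infty\min(f(x),C/y)^{3/2}y^{-1/2}\,dy\,dx\le C\int_\Real f\le C.
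\end{equation}
For $z\in\U_{1/2}$, the disk of radius $\operatorname{Im}z/6$ around $z$ lies in $\U_{3/4}$. Since $|F_I'|^{3/2}$ is subharmonic,
$$w_I^{3/2}\le C\int_{\U_{3/4}}|F_I'|^{3/2}y^{-7/8}=C\int_{x_I+t\,\U_{3/4}}|F'|^{3/2}y^{-1/2}(y/t)^{-3/8}.$$

Take independent fair bits $\omega_i$, $i\in\Integer$, and let the intervals of length $2^j$ have endpoints $2^j\Integer+\sum_{i<j}\omega_i2^i$. Each partition has a uniformly distributed offset, and almost surely every bounded set lies in one interval. Fix a point of height $y$. The expected number of intervals of length $t$ for which $x_I+t\,\U_{3/4}$ contains it equals the length of the horizontal section of $\U_{3/4}$ at height $y/t$. This is at most $Cy/t$, and is zero if $y>2t$. The sum of $(y/t)^{5/8}$ over dyadic $t\ge y/2$ is bounded. By \eqref{e:hl}, the expectation of $\sum_Iw_I^{3/2}$ is at most $C$.
\end{proof}

Fix such a grid. The \emph{label} of $x\in\Real$ is $a=\lfloor Ns(x)+\frac12\rfloor$. It is non-decreasing in $x$, and $|X(x)-p_a|\le2/N$. The labels $a\le b\le c$ of an interval are those of its left endpoint, midpoint and right endpoint. Put $\bar w_I=w_I+1/N$.

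\begin{lemma}\label{lem:patch}
For each grid interval $I$ there is a patch $\Psi_I$ with the labels of $I$, whose cuts have length at most $C\bar w_I$, such that
$$\sup_\K|\Psi_I-X_I|\le C/N,\qquad E_D(\Psi_I|_Q)\le E_D(X_I|_Q)+Ch.$$
\end{lemma}
\begin{proof}
On $\U_{1/2}$ we have $|F_I'|\le w_Iy^{-3/4}$, and $w_I\le C$. Thus the paths $X_I\circ\tau_i$ have length at most $Cw_I$, the vertical limit $F_I(0)$ exists, and $|F_I-F_I(0)|\le C$ on $\U_{1/2}$.

Let $Y$ be the PL interpolant of $X_I$ on $\K$. Then $|Y-X_I|\le Ch^{1/4}=C/N$, and $|Y\circ\tau_i|\le Cw_I$. Cauchy's estimates bound the second derivatives of $X_I$ on $Q$, so $|\nabla Y-\nabla X_I|\le Ch$ there.

Expand $F_I-F_I(0)$ in powers of $2(z-z_j)/y_j$. The coefficients have norm at most $C$, and at the vertices assigned to $z_j$ the variable has modulus at most $\frac12$. Truncate and round the series as in Definition \ref{def:patch}. At the vertices other than the feet, the resulting patch satisfies
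$$\Psi_I-Y=p_a-X(x_I)+O(h^2).$$
At the feet $|\Psi_I-Y|\le2/N$. Each cut has $O(1/h)$ edges, of which only two end at a foot. All three estimates follow.
\end{proof}

Call $I$ \emph{active} if $w_I>1/N$ or its labels satisfy $a<b<c$. Two intervals of the second kind have different middle labels, since either their interiors are disjoint or one lies in a half of the other. So there are fewer than $N$ of them. For an interval of the first kind, $\bar w_I\le2N^{1/2}w_I^{3/2}$. Lemma \ref{lem:grid} gives
\begin{equation}\label{e:active}
\sum_{I\text{ active}}\bar w_I\le CN^{1/2}.
\end{equation}
In particular, finitely many intervals are active.

We build the assembly by a recursion on pairs $(\alpha,J)$, where $\alpha$ is a cut whose labels $(a,c)$ are those of the endpoints of $J$. Start with $\alpha_*$ and a long inactive interval with endpoint labels $(0,N)$. Given $(\alpha,J)$, descend from $J$: as long as the current interval is inactive, replace it by a half with the same endpoint labels. Such a half exists because $b\in\{a,c\}$.

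If the descent stops at an active interval $I$, use a seam from $\alpha$ to the upper cut $\beta$ of $\Psi_I$, and then the patch move of $\Psi_I$. Continue with the two lower cuts and the two halves of $I$. If the descent never stops, the intervals shrink to a point, so $c-a\le1$. Use a seam from $\alpha$ to the segment $\beta$ from $p_a$ to $p_c$, and then an end. Each active interval is used at most once, so the recursion is finite.

Every seam satisfies $\norm{\alpha-\beta}_\infty\le C/N$. To see this, note that if $J$ is a half of $J'$, then $X_J\circ\tau_0$ equals $X_{J'}\circ\tau_1$ or $X_{J'}\circ\tau_2$. If $J$ is active, Lemma \ref{lem:patch} therefore puts both $\alpha$ and $\beta$ within $C/N$ of $X_J\circ\tau_0$. If $J$ is inactive, this path has length at most $C/N$, so $\alpha$ stays within $C/N$ of $p_a$. So does $\beta$: either it is a segment of length at most $1/N$, or it approximates $X_I\circ\tau_0$ for an interval $I$ whose parent is inactive.

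A seam thus costs at most $N^{-2}+C(|\alpha|+|\beta|)/N$. Each patch takes part in three seams, and every seam involves a patch. The boxes $x_I+|I|Q$ have disjoint interiors, and $h\le N^{-2}\le\bar w_I/N$. By \eqref{e:active} the total cost is at most
$$E_D(X)+\frac CN\sum_{I\text{ active}}\bar w_I\le A(P)+CN^{-1/2}.$$
Theorem \ref{thm:lp} is proved.

\section{Computing least-area surfaces (Theorem \ref{thm:upper})}

We reduce a general surface to disks by two operations. To \emph{detach} a boundary circle is to cap it off in $\Sigma$ and span its curve by a separate disk. To \emph{split} along a path $\beta$ with endpoints on $\Gamma$ is to cut $\Sigma$ along an essential embedded arc joining the corresponding boundary points, and to assign $\beta$ to both sides of the arc.

Either operation gives a possibly disconnected surface $\Sigma'$ with a contour $\Gamma'$. Closed components are mapped to points. Every other component has smaller first Betti number than $\Sigma$. A map of $\Sigma'$ spanning $\Gamma'$ gives a map of $\Sigma$ spanning $\Gamma$ with the same area, by adding a tube of area zero or by gluing. Given $\beta$ and its two endpoint parameters, there are $O(1)$ topological types of splitting.

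\begin{lemma}\label{lem:split}
Let $\Sigma$ not be a disk, let $\Gamma$ be a normalized polygonal contour, and let $\eta$ be a small negative power of two. There is an explicit list of $\exp(O(\log^3(1/\eta)))$ polygonal paths of length $O(\log(1/\eta))$, such that some detachment, or some splitting along a listed path, satisfies
$$A_{\Sigma'}(\Gamma')\le A_\Sigma(\Gamma)+C\eta\log(1/\eta).$$
\end{lemma}
\begin{proof}
Take a smooth spanning map of area at most $A_\Sigma(\Gamma)+\eta$. Give $\Sigma$ the pull-back metric plus a small multiple of a fixed metric. The map is then $1$-Lipschitz, so its energy is at most the area of this metric, which we may take to be at most $A_\Sigma(\Gamma)+2\eta\le C$. Let $X$ be the harmonic map with the same boundary values. It is smooth on $\Sigma$, takes values in the unit ball, and obeys the same energy bound.

Now use the complete hyperbolic metric in the conformal class of the interior of $\Sigma$. Since $X$ lifts to a bounded harmonic function on the disk, $|\nabla X|\le C$ in this metric. The surface consists of a convex core of area $2\pi|\chi(\Sigma)|$ and one funnel for each boundary circle. Each funnel is attached along a closed geodesic and has metric $dt^2+\cosh^2t\,ds^2$, $t\ge0$. If one of these geodesics is shorter than $\eta$, its image has length at most $C\eta$. Cutting along it and adding two cones gives the required detachment.

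Otherwise all these geodesics have length at least $\eta$. Suppose that $\Sigma$ is not an annulus, and grow an inward collar of the boundary of the core until it first touches itself. Its width $t$ then satisfies $\eta\sinh t\le2\pi|\chi(\Sigma)|$. We obtain an essential simple geodesic arc across the core, of length $O(\log(1/\eta))$. At its two endpoints choose adjacent intervals of the boundary geodesics, each of length $\eta/5$ and disjoint from each other. For an annulus, use one such interval of the core geodesic for both funnels.

Put $t_0=3\log(1/\eta)$. Integrating in $s$ over one of these intervals, the Cauchy--Schwarz inequality gives
$$\int\Big(\int_{t_0}^\infty|\nabla X|\,dt\Big)^2ds\le2E_D(X)\int_{t_0}^\infty\frac{dt}{\cosh t}\le C\eta^3 .$$
So each interval contains the origin of a ray $s=\mathrm{const}$ whose part beyond $t_0$ has image of length at most $C\eta$. These rays are radial segments in a conformal annulus and extend smoothly to $\partial\Sigma$. Joining them through the intervals and the core gives an essential embedded arc. Apart from two ends with images of length $O(\eta)$, it consists of $O(\log(1/\eta))$ geodesic segments of length at most $1$.

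Lift such a segment to $[0,\rho]$ in the unit disk, where $\rho<\frac12$. Its image is $t\mapsto\sum_\nu e_\nu t^\nu$, $0\le t\le1$, with $|e_\nu|\le2^{1-\nu}$. Truncate at degree $2\log_2(1/\eta)$, round the coefficients toward zero to $\eta^3\Integer^d$, and sample at the multiples of $\eta$. Connect all the samples in order. Finally, connect the first and last samples to points of a fixed set of $O(1/\eta)$ parameters that divide $\Gamma$ into arcs of length at most $\eta$, chosen next to the endpoints of our arc.

The list consists of all polygonal paths with a description of this form, which takes $O(\log^3(1/\eta))$ bits. They have length $O(\log(1/\eta))$. For the path just constructed, $\Gamma'$ is within $C\eta$ of the boundary values of $X$ on the cut surface. Now apply (F2).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:upper}]
First let $\Sigma$ be a disk. After scaling by a constant, replace $\Gamma$ by a polygon $P$ as in Theorem \ref{thm:lp}, at distance $O(1/N)$ and with coordinates of $O(\log N)$ bits, where $N$ is of order $\eps^{-2}$. The least costs of assemblies of depth at most $t$, for all cuts, are obtained from those of depth at most $t-1$ by one pass over the moves. An optimal assembly is found after $O(N^2)$ passes. Output its disk together with the strip (F2) between $P$ and $\Gamma$.

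In general, use induction on the first Betti number. Try all the operations of Lemma \ref{lem:split}, with $\eta$ of order $\eps^2$. Each resulting contour is normalized by a translation and a scaling by a factor $O(\log(1/\eps))$. Solve each of its components to accuracy $\eps^2$, and undo the scaling and the operation. Compare the areas of the results to accuracy $\eps^2$ and output the smallest. The total error is $O(\eps^2\log^2(1/\eps))$, which is at most $\eps$ for small $\eps$. The depth of the recursion depends only on $\Sigma$, so the running time is as claimed.
\end{proof}

\section{Proof of optimality (Theorem \ref{thm:lower})}

For continuous, compactly supported PL functions on $\Real$, let $B(f,g)=\frac1{2\pi}\int|\xi|\,\hat f\,\overline{\hat g}\,d\xi$. This is the Dirichlet inner product of their harmonic extensions to $\Half$. It is invariant under translations and dilations, and
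\begin{equation}\label{e:kernel}
B(f,g)=-\frac1\pi\iint f'(x)g'(y)\log|x-y|=-\frac1\pi\iint\frac{f(x)g(y)}{(x-y)^2},
\end{equation}
where the last expression requires disjoint supports. The first integral is elementary. For rational data it can be evaluated in time polynomial in the input length and the number of digits required.

We pass from 3-SAT to Plateau's problem through an intermediate problem.

\begin{definition}
A \emph{selection problem} consists of finitely many intervals $J_i$ with disjoint interiors and, for each $i$, a list of options $(f_{is},c_{is})$, $1\le s\le m_i$. Here $f_{is}$ is a continuous PL function supported in $J_i$, $c_{is}$ is a number, and all data are rational. One minimizes, over choices $\mathbf s=(s_i)$,
$$\Phi(\mathbf s)=B(g_{\mathbf s},g_{\mathbf s})+\sum_ic_{is_i},\qquad g_{\mathbf s}=\sum_if_{is_i}.$$
The problem is \emph{normalized} if $J_i\subset[0,1]$, each $f_{is}$ is $1$-Lipschitz, and $|c_{is}|\le1$.
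\end{definition}

\subsection{From selection problems to contours}

Let $\delta>0$ be a small rational number, and let $D=[-1/\delta,1/\delta]\times[0,1/\delta]$ lie in the plane $z=0$ of $\Real^3$. Orient $\partial D$ counterclockwise. For a $1$-Lipschitz PL function $g$ supported in $[0,1]$, let $\Gamma_g$ be $\partial D$ with its side $y=0$ replaced by the curve $(x,0,\delta g(x))$. The following lemma is proved in the appendix.

\begin{lemma}\label{lem:graph}
$A(\Gamma_g)=2\delta^{-2}+\frac12\delta^2B(g,g)+O(\delta^3)$.
\end{lemma}

We now build one contour whose least-area surface chooses among all the curves $\Gamma_{g_{\mathbf s}}$.

\begin{lemma}\label{lem:contour}
Given $\delta$ and a normalized selection problem with $m=\sum m_i$ options, one can construct in polynomial time a rational number $A_0$ and a polygonal contour $\Gamma$ in $\Real^3$, of length and diameter $(m/\delta)^{O(1)}$, such that
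$$A_\Sigma(\Gamma)=A_0+\tfrac12\delta^2\min\Phi+O(\delta^3).$$
\end{lemma}
\begin{proof}
We take all boundary curves but one to be constant at the origin. Capping off these circles does not change the least area. So assume that $\Sigma$ has one boundary circle, and let $\mathfrak g$ be its genus.

\emph{Construction.} Let $x_i$ be the left endpoint of $J_i$ and $o_i=(x_i,0,0)$. Let $\lf_{is}$ be the loop at $o_i$ that follows the graph of $\delta f_{is}$ over $J_i$ in the plane $y=0$, and returns along the $x$-axis. By winding numbers, $A(\lf_{is})=\delta\int|f_{is}|$.

In the $(y,z)$-plane let $e=(0,1)$ and $\Q=\{y<0,\ z>1\}$. For $l\ge1$ consider the sector with apex $e$ spanned by $(-1,2l)$ and $(-1,2l+1)$. Apart from $e$, these sectors are disjoint and lie in $\Q$. The triangle $\triangle$ with vertices $e$, $e+(-1,2l)$ and $e+2\beta(-1,2l+1)$ has area $\beta$. A \emph{flag} of area $\beta$ at $o_i$ is the loop that rises from $o_i$ to $(x_i,0,1)$, runs counterclockwise around $\{x_i\}\times\partial\triangle$, and descends to $o_i$. Each flag below has its own sector.

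Put $M=2m+3\delta^{-2}$. Take flags $\lb_{is}$ at $o_i$, of areas $\beta_{is}>0$ defined by
$$A(\lf_{is})+2\beta_{is}=1-\tfrac12\delta^2c_{is}.$$
Take flags $\la_{is}$ at $o_i$ for $s\ge2$, and flags $\lc_1,\dots,\lc_{2\mathfrak g}$ at $o_1$. These have area $M$, and we call them \emph{large}. Define
$$\lw_{i1}=\lf_{i1}\lb_{i1},\qquad\lw_{is}=\la_{is}\,\lw_{i,s-1}\,\la_{is}^{-1}\,\lf_{is}\lb_{is}\,\la_{is}.$$
To form $\Gamma$, traverse $\partial D$ and insert the loop $\lw_{im_i}\lb_{i1}^{-1}\cdots\lb_{im_i}^{-1}$ at each $o_i$. Just before $\lw_{1m_1}$, insert also the product of commutators $[\lc_1,\lc_2]\cdots[\lc_{2\mathfrak g-1},\lc_{2\mathfrak g}]$. With $\mu=\sum(m_i-1)$, we claim that
\begin{equation}\label{e:exact}
A_\Sigma(\Gamma)=\mu M+\min_{\mathbf s}\Big(A(\Gamma_{g_{\mathbf s}})+\sum_i\sum_{t\ne s_i}\big(A(\lf_{it})+2\beta_{it}\big)\Big).
\end{equation}
The lemma then follows from Lemma \ref{lem:graph}, with $A_0=\mu(M+1)+2\delta^{-2}-\frac12\delta^2\sum_{i,t}c_{it}$.

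\emph{Upper bound.} The handles of $\Sigma$ span the commutators with area zero. For the rest we use (F3). Deleting the first or the last $\la_{it}$, together with one conjugated loop, reduces $\lw_{it}$ in either of two ways:
\begin{itemize}
\item to $\lw_{i,t-1}$, at a cost of at most $M+A(\lf_{it})+\beta_{it}$;
\item to $\lf_{it}\lb_{it}$, at a cost of at most $M+A(\lw_{i,t-1})$.
\end{itemize}
Fix $\mathbf s$. Use the first reduction for $t>s_i$. If $s_i\ge2$, use the second for $t=s_i$, and bound $A(\lw_{i,s_i-1})$ by repeating the first. This reduces $\lw_{im_i}$ to $\lf_{is_i}\lb_{is_i}$ at a cost of at most $(m_i-1)M+\sum_{t\ne s_i}(A(\lf_{it})+\beta_{it})$. Now delete each $\lb_{it}^{-1}$ with $t\ne s_i$, at cost $\beta_{it}$. After cancellation, the curve that remains is $\Gamma_{g_{\mathbf s}}$.

\emph{Lower bound.} Since $A(\Gamma_g)\le2\delta^{-2}+\delta$, the right side of \eqref{e:exact} is less than $(\mu+1)M$. It suffices to consider a PL spanning map $X$ with $E_A(X)<(\mu+1)M$. Let $Y$ be its projection to the $(y,z)$-plane. The projected contour winds once around the triangle of each $\la_{is}$. So almost every point of these $\mu$ triangles has an odd number of preimages. By the area bound, each of them contains a set of positive measure of points with exactly one preimage. For the same reason, the triangle of each $\lc_l$ contains a set of positive measure of points with none.

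Choose such a point in the triangle of each large flag, and draw the ray from it directed away from $e$. We may assume that the point avoids the images of edges and that the ray avoids the images of vertices. The preimages of the rays are then disjoint compact $1$-manifolds in $\Sigma$. For $\lc_l$, the preimage contains an arc joining the two occurrences of $\lc_l^{\pm1}$ on $\partial\Sigma$. For $\la_{is}$, it has one endpoint in the interior and three on $\partial\Sigma$, so it contains an arc joining two of these three. Since $\Sigma$ is oriented, the contour crosses the ray in opposite directions at the two ends of this arc. The arc therefore joins $\la_{is}^{-1}$ to one of the two occurrences of $\la_{is}$.

Cut $\Sigma$ along all these arcs. The two arcs of a commutator have interleaved endpoints, so cutting along them lowers the genus by one and leaves one boundary circle. Thus the commutator arcs leave a disk, which the other arcs divide into $\mu+1$ disks. The arc of $\la_{is}$ separates either $\lw_{i,s-1}$ or $\lf_{is}\lb_{is}$ from the rest of the boundary. By induction on $s$, the cuts within $\lw_{is}$ leave exactly one of the loops $\lf_{it}\lb_{it}$, $t\le s$, attached to the rest, and put each of the others on its own disk. Hence one \emph{main disk} carries $\partial D$, all the $\lb_{it}^{-1}$, and one loop $\lf_{is_i}\lb_{is_i}$ for each $i$. Every other disk carries one loop $\lf_{it}\lb_{it}$ with $t\ne s_i$. The remaining parts of the boundaries are loops at the points $o_i$, made of parts of large flags and images of cutting arcs.

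Consider the $1$-Lipschitz map $\Pi(x,y,z)=(x,\max(y,0),\min(z,1))$. It collapses $\Real\times\Q$ to a line, so
\begin{equation}\label{e:two}
E_A(X)\ge E_A(\Pi\circ X)+\int_\Q\#Y^{-1}.
\end{equation}
It sends all flags and cutting arcs into the tree formed by this line and the vertical segments above the $o_i$. Applying (F3) to each disk gives
$$E_A(\Pi\circ X)\ge A(\Gamma_{g_{\mathbf s}})+\sum_i\sum_{t\ne s_i}A(\lf_{it}).$$
In the last term of \eqref{e:two}, the triangles of the $\la_{is}$ contribute at least $\mu M$. Apart from the flags $\lb_{it}^{\pm1}$, the boundary of every disk projects into the union of $\{y\ge0,z\le1\}$ and the sectors of the large flags. This union is star-shaped about $e$ and misses the interior of the triangle of $\lb_{it}$. So for $t\ne s_i$, the boundaries of two different disks have winding numbers $1$ and $-1$ around that triangle, and it contributes at least $2\beta_{it}$. This proves \eqref{e:exact}.
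\end{proof}

\subsection{From formulas to selection problems}

Let $T$ be the shift $Tf(x)=f(x-1)$. For a Laurent polynomial $R$, let $\norm R$ be the sum of the absolute values of its coefficients. The next lemma, proved in the appendix, produces functions that interact under $B$ essentially only in prescribed pairs.

\begin{lemma}\label{lem:links}
There is an absolute constant $C_0$ with the following property. Let $K\ge2$ and $r\ge C_0K\log K$ be integers, and put $\sigma=(10^5K)^{-2r}$. Let $\theta\ge0$ be an even PL function of integral $1$, supported in $[-r,r]$. Suppose we are given finitely many disjoint pairs $\{i,i'\}$ of integers with $0<|i-i'|\le K$, called links, and a compactly supported PL function $\psi_i$ for each end $i$ of a link. Then there are rational polynomials $R_i$, of degree at most $r$ and with $\norm{R_i}\le1$, such that the functions
$$\phi_i=T^{10ri}\,R_i(T^{\pm1})\,(1-T^{\pm1})^r\,\theta$$
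(with the minus sign at the left end of a link, and the plus sign at the right end) satisfy:
\begin{enumerate}[(i)]
\item $B(\phi_i,\phi_{i'})\le-\sigma$ for each link;
\item $|B(\phi_i,\phi_j)|\le2^{-r}\sigma$ for all other pairs $i\ne j$;
\item $|B(\phi_i,\psi_i)|\le\sigma^2$.
\end{enumerate}
For rational data, the $R_i$ can be computed in time polynomial in $r$ and the length of the data.
\end{lemma}

We call $10ri$ the \emph{site} of $\phi_i$. The support of $\phi_i$ lies within distance $3r$ of its site.

We use the lemma at two levels. Short links carry $k$ numbers along the line, in $k$ lanes. This lets all the intervals of one lane in a long block act together, as a single function of large width. Long links between such wide functions carry $k$ numbers per lane. Different lanes use different widths, and therefore do not interfere.

\begin{lemma}\label{lem:sat}
Let $k$ be large and odd. Given a 3-SAT formula with at most $k^3$ variables and $k^3$ clauses, one can construct in time $\exp(O(k\log k))$ a normalized selection problem and a rational $\Delta\in(0,1]$, with $\log(1/\Delta)=O(k\log^5k)$, such that $\min\Phi\le\Delta/4$ if the formula is satisfiable and $\min\Phi\ge3\Delta/4$ otherwise.
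\end{lemma}
\begin{proof}
Set
\begin{gather*}
K=4k,\qquad r=k\lceil\log k\rceil^2,\qquad r_0=4k\lceil\log k\rceil^4,\qquad\rho=k^3,\\
\sigma_0=(10^5K)^{-2r_0},\qquad\sigma_1=(10^5K)^{-2r},\\
W=30r_0(k+1),\qquad\lambda_j=k\rho^{j+1}W\quad(0\le j\le k).
\end{gather*}
We write $Z$ for any quantity bounded by $\exp(O(k\log k))$. Thus $\lambda_k\le Z$. As $k\to\infty$ we have $Z=2^{o(r)}$ and $\sigma_1^{-1}=2^{o(r_0)}$.

\emph{Layout.} Starting at $0$, allot to each clause a \emph{stretch} of the line of length $20rk\lambda_k$. Divide the stretches into \emph{columns} of length $W$. Divide each column into $k+1$ \emph{cells} of length $30r_0$, numbered $0,\dots,k$. The cells are the intervals of the selection problem, and there are at most $Z$ of them. The cells numbered $j$ form \emph{lane} $j$. For $j\ge1$, the $u$-th \emph{block} of lane $j$ consists of its cells in $[20r\lambda_ju,\,20r\lambda_j(u+1)]$.

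Divide the variables into $k^2$ groups of size at most $k$, indexed by pairs $(j,u)$ with $1\le j\le k$ and $u\in\Integer/k$. Block $u$ of lane $j$ represents the group $(j,u\bmod k)$. Every stretch contains a block representing each group. We write assignments as integers in $[0,2^k)$.

The \emph{state} of a cell in a lane $j\ge1$ is an assignment of the group of its block. The state of a cell in lane $0$ is a satisfying assignment of the clause of its stretch. For each variable of a clause, choose a column of the stretch that meets a block representing the variable's group, with different columns for different variables. In this column, the state of the cell in lane $0$ also includes an assignment of the group, which must agree with the clause assignment on that variable.

We impose equality constraints, called links. \emph{Short links} equate
\begin{itemize}
\item the states of consecutive cells of a block;
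\item the clause assignments of consecutive cells of lane $0$ in a stretch;
\item in each chosen column, the group assignment in lane $0$ and the state of the cell representing that group.
\end{itemize}
\emph{Long links} equate the states of the first cells of blocks $u$ and $u+k$ of a lane. The formula is satisfiable if and only if states can be chosen to satisfy all links. An end $p$ of a link is a \emph{port} of its cell, and $q_p$ denotes the integer compared there.

\emph{Functions for short links.} A cell has at most three short ports. Place them at the sites at distances $5r_0,15r_0,25r_0$ from its left end. The ends of a short link are at most $3k+5\le K$ sites apart.

For $j\ge1$, the \emph{antennas} of lane $j$ are the centers of its cells in the columns numbered $j\rho$ modulo $k\rho$. They are integers, and form a progression of step $\lambda_0$. Any two antennas, in any lanes, are at least $(\rho-1)W$ apart. Let $\Lambda(x)=\max(1-|x|,0)$, and for an antenna $\nu$ let $\Lambda_\nu=T^\nu\Lambda$.

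Apply Lemma \ref{lem:links}, translated, with $r_0$ in place of $r$ and $\theta=\Lambda$. Take $\psi_p=\Lambda_\nu$ for an antenna $\nu$ nearest to the site of $p$. This gives for each short port a function $\phi_p$ supported in its cell. For every other antenna, the support of $\Lambda_\nu$ is at distance at least $\rho r_0$ from the interval of radius $3r_0$ around the site. Moving the $r_0$ finite differences in $\phi_p$ onto the kernel in \eqref{e:kernel} gives
$$|B(\phi_p,\Lambda_\nu)|\le\frac{(r_0+1)!}{(\rho r_0)^{r_0+2}}\le\rho^{-r_0}.$$
Together with (iii), this shows that for large $k$
\begin{equation}\label{e:mixed}
|B(\phi_p,\Lambda_\nu)|\le\sigma_0\quad\text{for all short ports $p$ and antennas $\nu$.}
\end{equation}

\emph{Functions for long links.} For $j\ge1$ let $\nu_j\in[0,\lambda_0)$ be the first antenna of lane $j$. Use the sites $\nu_j+5r\lambda_j+10r\lambda_ji$, $i\ge0$. The link from block $u$ to block $u+k$ joins the sites numbered $2u+1$ and $2(u+k)$. Since $\rho$ is odd, the averaging operator
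$$U_j=\rho^{-j}\sum_{|l|<\rho^j/2}T^{l\lambda_0}$$
has norm $1$. The function $U_j^r\Lambda$ is even and non-negative, has integral $1$, and is supported in $[-r\lambda_j,r\lambda_j]$. Apply Lemma \ref{lem:links} with $\theta(x)=\lambda_j(U_j^r\Lambda)(\lambda_jx)$ and $\psi_i=0$, and undo the dilation. For a long port $p$ with site $x_p$ we obtain
$$\phi_p=T^{x_p}\,R_p(T^{\pm\lambda_j})\,(1-T^{\pm\lambda_j})^r\,U_j^r\Lambda .$$
Within lane $j$, properties (i) and (ii) hold with $\sigma=\sigma_1\lambda_j^{-2}$. Each $\phi_p$ is a combination of the functions $\Lambda_\nu$ at antennas of its own block, and the absolute values of its coefficients sum to at most $2^r$.

Now let $p,p'$ be long ports in lanes $i<j$. By translation invariance and Cauchy--Schwarz,
$$|B(R(T)\Lambda,R'(T)\Lambda)|\le B(\Lambda,\Lambda)\,\norm{R(T^{-1})R'(T)}$$
for all Laurent polynomials $R,R'$. For $\phi_p$ and $\phi_{p'}$, the product on the right contains the factor $\big((1-T^{\pm\lambda_i})U_j\big)^r$. By cancellation, $\norm{(1-T^{\pm\lambda_i})U_j}=2\rho^{i-j}\le2/\rho$. The other factors have norms with product at most $2^r$. Hence, for large $k$,
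\begin{equation}\label{e:lanes}
|B(\phi_p,\phi_{p'})|\le C(4/k^3)^r\le2^{-r}\sigma_1 .
\end{equation}

\emph{The options.} For a link $e=\{p,p'\}$ put $\sigma_e=-B(\phi_p,\phi_{p'})$ and $t_p=\sigma_e-B(\phi_p,\phi_p)$. With $f=q_p\phi_p+q_{p'}\phi_{p'}$ we have
\begin{equation}\label{e:square}
B(f,f)+t_pq_p^2+t_{p'}q_{p'}^2=\sigma_e(q_p-q_{p'})^2 .
\end{equation}
Let $\alpha_\nu$ be the coefficient of $\Lambda_\nu$ in the sum of the functions of all long ports. Let $q_\nu$ be the state of the cell containing $\nu$. Set
$$\kappa=\sigma_0^{1/2}\,2^{-r_0/4},\qquad\Delta=\kappa^2\sigma_1\lambda_k^{-2}=\sigma_0\,2^{-r_0/2-o(r_0)}.$$
Each cell has one option for each of its states, namely
$$f=\sum_{p\text{ short}}q_p\phi_p+\kappa\sum_\nu q_\nu\alpha_\nu\Lambda_\nu,\qquad c=\sum_{p\text{ short}}t_pq_p^2+\kappa^2\sum_{p\text{ long}}t_pq_p^2 .$$
Here the sums run over the ports and the antenna, if any, of that cell.

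\emph{The gap.} Fix a state for every cell. Summing now over all cells, write $g_{\mathbf s}=G+\kappa H$ with $G=\sum_{p\text{ short}}q_p\phi_p$ and $H=\sum_\nu q_\nu\alpha_\nu\Lambda_\nu$. By (ii), the unlinked pairs of short ports contribute $O(Z2^{-r_0}\sigma_0)=o(\Delta)$ to $B(G,G)$. By \eqref{e:mixed} and $\kappa\le2^{-r_0}$, we have $\kappa|B(G,H)|\le Z2^r\kappa\sigma_0=o(\Delta)$. So \eqref{e:square} gives
$$\Phi=\sum_{e\text{ short}}\sigma_e(q_p-q_{p'})^2+\kappa^2\Big(B(H,H)+\sum_{p\text{ long}}t_pq_p^2\Big)+o(\Delta).$$
The middle term is always $O(Z4^r\kappa^2)=o(\sigma_0)$. If some short link is violated, it follows that $\Phi\ge\sigma_0/2\ge\Delta$.

If all short links hold, the state is constant on each block, and $H=\sum_{p\text{ long}}q_p\phi_p$. By (ii) and \eqref{e:lanes}, the unlinked pairs of long ports contribute $O(\kappa^2Z2^{-r}\sigma_1)=o(\Delta)$. Hence
$$\Phi=\kappa^2\sum_{e\text{ long}}\sigma_e(q_p-q_{p'})^2+o(\Delta),$$
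where $\kappa^2\sigma_e\ge\Delta$. Thus $\Phi=o(\Delta)$ if all links hold, and $\Phi\ge\Delta-o(\Delta)$ otherwise.

Finally, round the numbers $c$ to rationals with total error $o(\Delta)$, and dilate the union of the cells to $[0,1]$. Divide all functions by an integer $L\le Z4^{r_0}$, and all numbers $c$ and $\Delta$ by $L^2$, so that the problem is normalized. Then $\log(1/\Delta)=O(r_0\log k)=O(k\log^5k)$. The data consist of at most $Z$ numbers with $k^{O(1)}$ bits each, and are computed in time $Z$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:lower}]
Given a formula with at most $v$ variables and $v$ clauses, take the least odd $k\ge v^{1/3}$. Apply Lemma \ref{lem:sat}, and then Lemma \ref{lem:contour} with $\delta$ a small constant multiple of $\Delta$. The value of $A_\Sigma(\Gamma)$ to within $\delta^2\Delta/20$ decides satisfiability.

Replace the constant curves by tiny triangles. Move the vertices, one at a time, to nearby points of a fine grid so that no four are coplanar. This takes polynomial time and makes the polygons simple and disjoint. By (F2), it can be done with a change of $o(\delta^2\Delta)$ in the least area. Regarding the contour as a subset of $\Real^d$ does not change its least area, since projection to $\Real^3$ does not increase area.

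After normalization, the contour has $n=\exp(O(k\log k))$ bits, and an accuracy $\eps$ with $\log(1/\eps)=\Theta(k\log^5k)$ suffices. An algorithm as in the theorem would decide the formula in time $\exp(O(k^3/\log k))=2^{o(v)}$, contrary to ETH.
\end{proof}

\section{Appendix}

\begin{proof}[Proof of Lemma \ref{lem:graph}]
Let $u$ be the Poisson extension of $g$ to $\Half$, and put $b=B(g,g)=\int_\Half|\nabla u|^2$. Then $b\le\norm g_2\norm{g'}_2\le1$. For $\zeta\in\Half$ with $|\zeta|\ge2$ we have $|u|\le C/|\zeta|$ and $|\nabla u|\le C/|\zeta|^2$. Everywhere in $\Half$ we have $|\nabla u(\zeta)|\le\frac1\pi\int_0^1|t-\zeta|^{-1}dt$.

For the upper bound, take a cutoff function $\chi$ equal to $1$ for $|\zeta|\le1/(2\delta)$ and to $0$ for $|\zeta|\ge1/\delta$, with $|\nabla\chi|\le C\delta$. Then $\int_D|\nabla(\chi u)|^2\le b+C\delta^2$. The graph of $\delta\chi u$ over $D$ spans $\Gamma_g$ and has area at most $2\delta^{-2}+\frac12\delta^2b+C\delta^4$. Approximating $\chi u$ in the Sobolev norm by Lipschitz functions with the same boundary values gives the same bound for $A(\Gamma_g)$.

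For the lower bound, we may assume by projection that the spanning disk $X$ lies in the half-space $y\ge0$. Let $v$ be a harmonic conjugate of $u(x,y+\delta)$. It is smooth for $y\ge0$, with $|\nabla v|\le C\log(1/\delta)$ and $\int_\Half|\nabla v|^2\le b$. The form
$$\omega=\sqrt{1-\delta^2|\nabla v|^2}\;dx\wedge dy+\delta\,dz\wedge dv$$
is closed and has norm $1$. By Stokes' theorem,
$$E_A(X)\ge\int X^*\omega=\int_D\sqrt{1-\delta^2|\nabla v|^2}+\delta^2\int_\Real g(x)\,v_x(x,0)\,dx .$$
The first term is at least $2\delta^{-2}-\frac12\delta^2b-C\delta^4\log^2(1/\delta)$. Since $v_x(x,0)=-u_y(x,\delta)$, the last integral equals
$$\frac1{2\pi}\int|\xi|e^{-\delta|\xi|}|\hat g|^2\,d\xi\ge b-\delta\norm{g'}_2^2\ge b-\delta .$$
Adding these gives $E_A(X)\ge2\delta^{-2}+\frac12\delta^2b-C\delta^3$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:links}]
Put $K'=10^5K$ and $n_0=4K'+2$, so that $n_0\le r$ if $C_0$ is large. We treat the links one at a time, using the same polynomial $R$, of degree at most $n_0$, at both ends. At each end $i$ we ask that $\phi_i$ be $B$-orthogonal to $\psi_i$, and to every function $\phi_j$ of an earlier link with $|i-j|\le K'$. These are at most $n_0$ homogeneous linear equations in the $n_0+1$ coefficients of $R$.

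Replace the coefficients of the equations by rationals, with errors at most $\sigma^2/2$. Find a solution with $\norm R=1$ by Gaussian elimination. Then round it toward zero, so that $\frac12\le\norm R\le1$ and each original equation holds up to $\sigma^2$. The coefficients of the equations are at most $4^r$ times the largest of $B(\theta,\theta)$ and the $B(\psi_i,\psi_i)$. So the same polynomial number of bits suffices for every link. This gives the running time, property (iii), and property (ii) for $|i-j|\le K'$.

If $|i-j|>K'$, the intervals of radius $3r$ around the two sites are at distance at least $L=10rK'$. Move all $2r$ finite differences onto the kernel in \eqref{e:kernel}. Since $\norm{R_i},\norm{R_j}\le1$ and $\int\theta=1$, we get
$$|B(\phi_i,\phi_j)|\le\frac{(2r+1)!}{L^{2r+2}}\le\Big(\frac{2r}L\Big)^{2r}=25^{-r}\sigma .$$
This completes the proof of (ii).

For a link $i<i'$, insert $(y-x)^{-2}=\int_0^\infty te^{-t(y-x)}dt$ in \eqref{e:kernel}. The two functions are mirror images of each other, so
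$$-B(\phi_i,\phi_{i'})=\frac1\pi\int_0^\infty t\,e^{-10r(i'-i)t}\,R(e^{-t})^2\,(1-e^{-t})^{2r}\Big(\int\theta(x)e^{tx}dx\Big)^2dt .$$
The integrand is non-negative, and its last factor is at least $1$ because $\theta$ is even. For $1/K\le t\le2/K$ we have $e^{-10r(i'-i)t}\ge e^{-20r}$ and $1-e^{-t}\ge1/(2K)$.

Take $n_0+1$ values of $t$ in this interval, with spacing $1/(K(n_0+1))$. Lagrange interpolation at the points $e^{-t}$, together with $\norm R\ge\frac12$, shows that $|R(e^{-t})|\ge e^{-CK\log K}$ at one of them. Averaging over translates of these values gives $\int_{1/K}^{2/K}R(e^{-t})^2dt\ge e^{-CK\log K}$, with an absolute constant $C$. If $C_0$ is large enough, it follows that
$$-B(\phi_i,\phi_{i'})\ge e^{-21r}(2K)^{-2r}\ge(10^5K)^{-2r},$$
which is (i).
\end{proof}

\end{document}
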